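\documentclass[11pt,fleqn]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cube}{\{0,1\}^n}
\newcommand{\A}{\mathcal A}
\newcommand{\Pa}{\mathcal P}
\newcommand{\Li}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\epsilon}
\newcommand{\noi}{\noindent}
\newcommand{\blt}{\smallskip\noindent --\, }

\title{A Khintchine inequality for codewords of small weight and small-set expanders with polynomially many large eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
H{\aa}stad conjectured that in a sufficiently pseudorandom binary linear code of length $n$ and distance $d \le n^{\alpha}$, the characters indexed by the codewords of weight at most $kd$ satisfy a Khintchine inequality with a constant independent of $n$. We prove this for every $k$. The only pseudorandomness needed is a lower bound on one generalized Hamming weight of the code. Random linear codes have this property even when $d$ is a small constant fraction of $n$.

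As a consequence, for every $\e > 0$ there are arbitrarily large $N$-vertex graphs in which all small sets have expansion at least $1-\e$, and which have $N^{\Omega_{\e}(1)}$ eigenvalues that are at least $1-\e$. The short code construction gives $\exp\big(\log^{c(\e)} N\big)$ such eigenvalues, and a theorem of Arora, Barak and Steurer allows at most $N^{O(\e)}$. We also disprove a related conjecture of Samorodnitsky for non-linear codes.
\end{abstract}

\section{Introduction}

\noi Let $C \subseteq \cube$ be a linear code with minimal distance $d$. This paper is about the additive structure of the codewords of $C$ whose weight is comparable to $d$.

Interest in these codewords goes back to Kalai and Linial \cite{kl}. They saw that a strong bound on their number would improve the first linear programming bound \cite{mrrw}. Their number can be exponential \cite{abv}, and Samorodnitsky \cite{sam} proposed to bound a smaller quantity instead: the ratio $\|f\|_4/\|f\|_2$ for functions $f$ whose Fourier transform is supported on these codewords. The bounds of \cite{mrrw} have recently been improved by other methods \cite{oai,ag} (see also \cite{barg,salmon}), but these methods do not address this ratio.

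The proposal in \cite{sam} was influenced by a conjecture of H{\aa}stad, which is recorded there. Fix $0<\alpha<1$ and $k \ge 1$, and let $C$ be a suitably pseudorandom (`nice') linear code with $d \le n^{\alpha}$. The conjecture is that
\begin{equation}
\label{hastad}
\|f\|_4 ~\le~ K(\alpha,k) \cdot \|f\|_2
\end{equation}
whenever $\widehat f$ is supported on codewords of weight at most $kd$. Finding the right notion of a nice code is part of the problem. The hypercontractive inequality \cite{bonami} gives (\ref{hastad}) with the constant $3^{kd/2}$. For random linear codes of constant rate, \cite{sam} obtains a constant independent of $n$ for a single weight between $d$ and $(1+\e_0)d$, where $\e_0$ is small. In that range every non-zero vector has a bounded number of representations as a sum of two of the codewords. For large $k$ this number may be exponential in $d$.

We prove (\ref{hastad}) for all $k$. Let $d_t(C)$ be the $t$-th {\it generalized Hamming weight} of $C$ \cite{wei}. This is the smallest size of the support of a $t$-dimensional subspace of $C$, and it is infinite if there is no such subspace.

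\begin{theorem}
\label{thm:linear}
For every integer $k \ge 1$ there are constants $t_0(k)$ and $c(k)$ with the following property. Let $C \subseteq \cube$ be a linear code and let $w > 0$. Assume that for some $t \ge t_0(k)$,
\[
d_t(C) ~\ge~ \frac{t \cdot w}{k}.
\]
Let $\widehat f$ be supported on codewords of weight at most $w$. Then every function $g$ of degree at most $w$ satisfies
\[
\|fg\|_2 ~\le~ 2^{c(k) t} \cdot \|f\|_2 \|g\|_2 .
\]
In particular, $\|f\|_4 \le 2^{c(k)t/2} \cdot \|f\|_2$.
\end{theorem}

\noi We add a few remarks.

\blt For $w = kd$ the hypothesis reads $d_t(C) \ge td$. The hypothesis $d_t(C) \ge td/2$ serves equally well, with $2k$ in place of $k$. So we may call a code nice if, for one large constant $t$, any $t$ independent codewords cover at least $td/2$ coordinates. No upper bound on $d$ is needed.

\blt Generalized weights are the natural obstruction. If a $t$-dimensional subspace of $C$ has support of size at most $w$, then the sum of the corresponding characters has $\|f\|_4 = 2^{t/4}\|f\|_2$.

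\blt All moments are covered. Apply the theorem with $mw$ and $mk$ in place of $w$ and $k$, taking $g = f, f^2, \ldots, f^{m-1}$. This gives $\|f\|_{2m} \le 2^{c(mk)t} \|f\|_2$, provided $t \ge t_0(mk)$.

\blt Conjecture 1.2 of \cite{sam} asks for a weaker inequality, near the minimal weight, for {\it all} linear codes. Theorem~\ref{thm:linear} implies it for nice codes. We do not settle it in general, and we obtain no new bound on the rate of codes.

\subsection{Random linear codes and small-set expansion}

\noi In this paper a {\it random linear code of redundancy $r$} is the kernel of a uniformly random $r \times n$ binary matrix. Such codes are nice.

\begin{proposition}
\label{pro:random}
For every integer $k \ge 1$ there are constants $\delta_0 = \delta_0(k) > 0$ and $K = K(k)$ such that the following holds. Let $1 \le d \le \delta_0 n$ be an integer, and let $C$ be a random linear code of redundancy $r = \lceil d \log_2(n/d) \rceil$. Then:
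\begin{enumerate}
\item $C$ has at least $2^d$ codewords of weight at most $4d$.
\item With probability at least $1 - \frac1n$, every $f$ whose Fourier transform is supported on codewords of weight at most $kd$ satisfies $\|f\|_4 \le K \|f\|_2$.
\end{enumerate}
A code of dimension at least $n-r$ with both properties can be found deterministically in time $2^{O_k(n)}$.
\end{proposition}

\noi By the first claim, the minimal distance of $C$ is at most $4d$. Hence the second claim, used with $4k$, proves H{\aa}stad's conjecture for random linear codes, for all $\alpha$ and $k$.

The fact that $d$ may be linear in $n$ has a consequence in spectral graph theory. In a regular graph, the {\it expansion} of a set $S$ of vertices is the probability that a random edge starting in $S$ ends outside $S$. Eigenvalues of a graph are those of its normalized adjacency matrix. The subexponential algorithms of Arora, Barak and Steurer \cite{abs} for small-set expansion and unique games rest on the following theorem: an $N$-vertex graph with at least $N^{100\eta/\gamma}$ eigenvalues above $1-\eta$ has a set of at most $N^{1-\eta/\gamma}$ vertices with expansion at most $\sqrt{\gamma}$. Thus a graph in which all small sets expand well has at most $N^{O(\e)}$ eigenvalues above $1-\e$.

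It is asked in \cite{abs} how many such eigenvalues there can be. The noisy hypercube has polylogarithmically many. The short code graphs of Barak, Gopalan, H{\aa}stad, Meka, Raghavendra and Steurer \cite{short} have $\exp\big(\log^{c(\e)} N\big)$, where $c(\e)$ tends to $0$ with $\e$. To our knowledge this has remained the best lower bound. We show that the answer is polynomial.

\begin{theorem}
\label{thm:sse}
For every $0 < \e < 1$ there are constants $\rho, \mu > 0$ and arbitrarily large $N$ for which there is a regular $N$-vertex multigraph with the following properties.
\begin{enumerate}
\item Every non-empty set of at most $\mu N$ vertices has expansion at least $1-\e$.
\item At least $N^{\rho}$ eigenvalues are at least $1-\e$.
\end{enumerate}
The graph is a Cayley graph of an elementary abelian $2$-group. It has degree $(\log N)^{O_{\e}(1)}$, and it can be constructed deterministically in time $N^{O_{\e}(1)}$.
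\end{theorem}

\blt The graph is a constant power of the lazy walk on the quotient $\cube / C^{\perp}$, with $C$ as in Proposition~\ref{pro:random}. This is the quotient used in \cite{ft} to study the linear programming bound. Unlike \cite{short}, we use neither algebraic codes nor local testability.

\blt Our exponent $\rho$ is very small: $1/\rho$ is a tower of four exponentials in a polynomial of $1/\e$. We do not know whether $\rho$ can be polynomial in $\e$.

\subsection{General families and general codes}

\noi Linearity plays no role in the main argument. We identify vectors in $\cube$ with subsets of $[n]$.

\begin{definition}
A family $\A$ of subsets of $[n]$ is {\it $(w,k,L,K)$-sparse} if its members have size at most $w$ and, for every $W \subseteq [n]$ with $|W| \le Lw$, at most $K$ members $x \in \A$ satisfy $|x \setminus W| \le w/k$.
\end{definition}

\begin{theorem}
\label{thm:main}
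For every integer $k \ge 1$ there are constants $L = L(k)$ and $c_0 = c_0(k)$ with the following property. Let $\A$ be $(w,k,L,K)$-sparse, where $K \ge 2$. Let $\widehat f$ be supported on $\A$, and let $g$ have degree at most $w$. Then
\[
\|fg\|_2 ~\le~ K^{c_0} \cdot \|f\|_2 \|g\|_2 .
\]
\end{theorem}

\blt For sets of characters chosen {\it independently} at random, Khintchine inequalities go back to Bourgain's solution of the $\Lambda(p)$ problem \cite{bourgain}. A random linear code has exponentially many light codewords but only $O(n^2)$ random bits. This is why we look for a deterministic criterion.

\blt The idea of the proof is as follows. An extremal pair $f,g$ defines random sets $X, Y, Z$ with $X \subseteq Y \cup Z$, and we have to show that $I(X;Y) + I(X;Z) \ge H(X) - O(1)$. If $Y$ and $Z$ revealed how they cut $X$, this would be subadditivity of entropy. The exponential constant in hypercontractivity is the price of not knowing the cut. We take several independent cuts of the same $X$, and observe them on a small random sample of coordinates, where describing the cuts is cheap. If the inequality fails, the pieces of $X$ are nearly independent on the sample. In a sparse family a small piece is determined by the rest, so it has almost no entropy. It follows that the cuts essentially coincide.

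\blt Several ingredients are familiar. The passage from extremal functions to entropy is the duality behind Brascamp--Lieb type inequalities \cite{cc}. Lemma~\ref{lem:sample} is related to the fingerprint method of Kleitman and Winston \cite{kw}, and to conditioning on a few random coordinates, as in \cite{rt}.

\medskip
\noi Finally we consider the second conjecture of \cite{sam} (Conjecture 1.7 there), which concerns non-linear codes. Let $G(C,i)$ be the graph on $C$ joining codewords at distance $i$. A graph is {\it $t$-balanced} if the ratio of edges to vertices in every induced subgraph is at most $t$ times this ratio in the whole graph. Let $\lambda$ be the vector of eigenvalues of $G(C,d)$, with norms taken in the uniform probability measure. A special case of the conjecture says that $\|\lambda\|_4 \le 2^{o(n)} \|\lambda\|_2$ whenever $C$ has distance $d = \lfloor \delta n \rfloor$ and $G(C,d)$ is $2^{o(n)}$-balanced. This is false, even for codes meeting the Gilbert--Varshamov bound.

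\begin{proposition}
\label{pro:stars}
Let $0 < \delta < \frac12$, let $n$ be large, and let $d = \lfloor \delta n \rfloor$. There is a code $C \subseteq \cube$ of minimal distance $d$ and size at least $2^{n-2}\big/\sum_{j \le d} \binom nj$ such that $G(C,d)$ is $1$-balanced and $\|\lambda\|_4 \ge 2^{\Omega_{\delta}(n)} \|\lambda\|_2$.
\end{proposition}

\noi The graph in this example is far from regular. The version of the conjecture for regular graphs remains open.

\medskip
\noi {\bf Organization of this paper}: The next subsection fixes notation. Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Section~\ref{sec:codes} deduces Theorem~\ref{thm:linear}, Proposition~\ref{pro:random} and Theorem~\ref{thm:sse}. Section~\ref{sec:stars} proves Proposition~\ref{pro:stars}.

\subsection{Background, definitions, and notation}

\noi Logarithms are to base $2$. The sum $x+y$ is taken modulo $2$, so for sets it is the symmetric difference.

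\subsubsection{Fourier analysis}

\noi Norms and inner products of functions on $\cube$ refer to the uniform probability measure. The characters $\chi_x(u) = (-1)^{\sum_i x_i u_i}$ form an orthonormal basis, and we write $f = \sum_x \widehat f(x) \chi_x$. A real function has {\it degree} at most $w$ if $\widehat f(x) = 0$ whenever $|x| > w$. The functions on $\cube/C^{\perp}$ are those whose Fourier transform is supported on $C$.

\subsubsection{Entropy}

\noi We write $H$ for Shannon entropy and $I$ for mutual information. Besides the chain rule and submodularity, we use two standard consequences of them:
\begin{equation}
\label{ent1}
I(U;V \mid T,T') ~\le~ I(U;V \mid T) + H(T' \mid T),
\end{equation}
\begin{equation}
\label{ent2}
H(X \mid Y) + H(X \mid Z) - H(X) ~=~ H(X \mid Y,Z) - I(Y;Z) + I(Y;Z \mid X).
\end{equation}

\noi We also need to know how entropy behaves under conditioning on an event. Let $Q$ be obtained from a probability measure $P$ by conditioning on an event of probability at least $2^{-\kappa}$. Then the relative entropy $D(Q \| P)$ is at most $\kappa$. By the chain rule and data processing, so is the conditional relative entropy of any collection of variables given any other. Hence
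\begin{equation}
\label{ent3}
H_Q(U \mid V) ~\le~ \E_Q \log \frac{1}{P(U \mid V)} ~\le~ H_Q(U \mid V) + \kappa .
\end{equation}
Mutual information is the smallest relative entropy from a product measure. So if $U$ and $V$ are conditionally independent given $T$ under $P$, then
\begin{equation}
\label{ent4}
I_Q(U;V \mid T) ~\le~ \kappa .
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

\noi Set
\[
M = 4^k, \qquad \theta = \frac{1}{28 M^2 2^M}, \qquad L = 2^{4k/\theta^2}.
\]
We may assume that $\A$ is non-empty. We may also assume that $w \le n$. Otherwise, taking $W = [n]$ gives $|\A| \le K$, and then $\|f\|_{\infty} \le \sqrt K \|f\|_2$.

\subsection{An extremal distribution}

\noi Let
\[
\Gamma ~=~ \max \sum_{x+y+z = 0} \alpha(x) \beta(y) \gamma(z).
\]
The maximum is over nonnegative vectors $\alpha, \beta, \gamma$ of Euclidean length $1$. Here $\alpha$ is indexed by $\A$, $\beta$ by the sets of size at most $w$, and $\gamma$ by the sets of size at most $2w$. Taking $y = \emptyset$ shows that $\Gamma \ge 1$. By Parseval's identity, $\|fg\|_2 \le \Gamma \|f\|_2 \|g\|_2$. So it suffices to prove that $\log \Gamma \le c_0(k) \log K$.

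Fix maximizers $\alpha,\beta,\gamma$, and let $(X,Y,Z)$ be a random triple with $X+Y+Z=0$ and with distribution
\[
P(x,y,z) ~=~ \frac{\alpha(x)\beta(y)\gamma(z)}{\Gamma}.
\]
The vector $\alpha$ maximizes a linear functional on the unit sphere, so $\sum_y \beta(y)\gamma(x+y) = \Gamma \alpha(x)$ for all $x \in \A$. The same reasoning applies to $\beta$ and $\gamma$. Hence the three marginals of $P$ are $\alpha^2$, $\beta^2$ and $\gamma^2$. It follows that with probability one
\begin{equation}
\label{pointwise}
P(X \mid Y) \cdot P(X \mid Z) ~=~ \frac{\alpha(X)\gamma(Z)}{\Gamma\beta(Y)} \cdot \frac{\alpha(X)\beta(Y)}{\Gamma\gamma(Z)} ~=~ \frac{P(X)}{\Gamma^2}.
\end{equation}
Apart from (\ref{pointwise}), we will only use that $X \in \A$, that $|Y|,|Z| \le 2w$, and that $X \subseteq Y \cup Z$.

\subsection{Choosing the cuts and the scale}

\noi Given $X$, let $(Y_1,Z_1), \ldots, (Y_M,Z_M)$ be conditionally independent copies of $(Y,Z)$. We keep the letter $P$ for the joint distribution.

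For $J \subseteq [M]$, the {\it pattern} of an element $v \in X$ is the vector $(1_{v \in Y_l})_{l \in J} \in \{0,1\}^J$. The {\it class} of a pattern is the set of elements of $X$ with this pattern. The all-zero and the all-one patterns are called {\it constant}. We say that $J$ is {\it regular} if $|J| \ge 2$ and the class of every non-constant pattern has size at most $\frac{w}{2k}$.

\begin{lemma}
\label{lem:regular}
For every outcome there is a regular set $J$.
\end{lemma}

\begin{proof}
Start with $J = [M]$. Suppose that a non-constant pattern has a class of size larger than $\frac{w}{2k}$. Split $J$ into two parts according to the bits of this pattern, and replace $J$ by the larger part. The elements of this class now have a constant pattern, and constant patterns remain constant. So the number of elements with a constant pattern grows by more than $\frac{w}{2k}$. Since $|X| \le w$, there are at most $2k-1$ such steps. At the end $|J| \ge M/2^{2k-1} = 2$.
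\end{proof}

For each outcome choose a regular $J$ by a fixed rule. Let $(i_0,j_0)$ be the first pair maximizing
\[
\log \frac{1}{P(X \mid Y_i, Z_j)}
\]
over all pairs of distinct $i,j \in J$. Let $\nu \ge 0$ be the least integer such that this maximum is at most $2^{\nu}$.

The triple $(J,i_0,j_0)$ takes at most $2^M M^2 \le 4^M$ values, and $\sum_{\nu \ge 0} 2^{-\nu-1} = 1$. Hence some value of $(J,i_0,j_0,\nu)$ has probability at least $4^{-M} 2^{-\nu-1}$. Fix this value, and let $Q$ be the measure $P$ conditioned on it. Put
\[
B = 2^{\nu}, \qquad \Delta = M(\theta B + 2) + \log K + \log B + 1 .
\]
The event on which we have conditioned has probability at least $2^{-\Delta}$. We will show that $B$ and $\log \Gamma$ are both $O_k(\Delta)$, and that the implied constant is small compared with $1/\theta$.

From now on, probabilities and entropies refer to $Q$, unless $P$ is written explicitly. In particular, $J$ is a fixed set, and it is always regular. We record four facts, for $l \in J$ and for distinct $i,j \in J$.

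First, by the choice of $\nu$,
\begin{equation}
\label{list}
X \in \Li(Y_i,Z_j) := \big\{x \in \A :~ P(x \mid Y_i,Z_j) \ge 2^{-B}\big\}, \qquad |\Li(Y_i,Z_j)| \le 2^B .
\end{equation}
Second, take logarithms in (\ref{pointwise}), average over $Q$, and use (\ref{ent3}). This gives
\begin{equation}
\label{excess}
H(X \mid Y_l) + H(X \mid Z_l) - H(X) ~\ge~ 2\log \Gamma - 2\Delta .
\end{equation}
Third, by (\ref{ent4}),
\begin{equation}
\label{copies}
I(Y_i;Z_j \mid X) ~\le~ \Delta .
\end{equation}
Fourth, by (\ref{ent3}) and the minimality of $\nu$,
\begin{equation}
\label{lower}
H(X \mid Y_{i_0},Z_{j_0}) ~\ge~ \frac B2 - \Delta .
\end{equation}
For $\nu = 0$ the last inequality holds because its right hand side is negative.

\subsection{Sampling coordinates}

\noi Let $s = \lceil \theta B n/(2w) \rceil$ and $\tau = 2ws/n$. Since $w \le n$, we have $\theta B \le \tau \le \theta B + 2$. Choose coordinates $v_1,\ldots,v_s \in [n]$ uniformly and independently of each other and of everything else. All entropies below are conditioned on $v_1,\ldots,v_s$, and we omit this from the notation. This conditioning does not affect (\ref{excess})--(\ref{lower}).

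Let $\pi$ be the string of length $s$ whose $m$-th entry is the pattern of $v_m$ if $v_m \in X$, and is $*$ otherwise. For a set of patterns $\Pa \subseteq \{0,1\}^J$, let $\pi_{\Pa}$ be obtained from $\pi$ by changing all entries outside $\Pa$ to $*$. For a single pattern $p$ we write $\pi_p$ for $\pi_{\{p\}}$, and $\pi_{-p}$ for the string corresponding to all the other patterns. Let $A_l$ be the set of patterns with $p_l = 1$, and let $U_l$ be its complement.

A set of size at most $2w$ contains on average at most $\tau$ of the sampled coordinates. Elements with a pattern in $A_l$ lie in $Y_l$. Elements with a pattern in $U_l$ lie in $X \setminus Y_l \subseteq Z_l$. In each of the following three entropies we therefore have to specify at most $\tau$ entries on average, each taking at most $2^M$ values. Since $M\tau \le \Delta$,
\begin{equation}
\label{cheap}
H(\pi \mid X) \le \Delta, \qquad H(\pi_{A_l} \mid Y_l) \le \Delta, \qquad H(\pi_{U_l} \mid Z_l) \le \Delta .
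\end{equation}

The sample is small, but it suffices to locate $X$ in the list (\ref{list}), even if one small class is hidden. This is the only place where sparsity is used.

\begin{lemma}
\label{lem:sample}
Let $i,j \in J$ be distinct. Let $\Pa$ consist of all the patterns, or of all the patterns except one non-constant pattern. Then
\[
H(X \mid \pi_{\Pa}, Y_i, Z_j) ~\le~ \Delta .
\]
\end{lemma}

\begin{proof}
Let $b$ be the set of elements of $X$ whose pattern is in $\Pa$. By regularity, $|X \setminus b| \le \frac{w}{2k}$. The string $\pi_{\Pa}$ tells us which of the sampled coordinates belong to $b$.

We define lists $\Li_0 \supseteq \Li_1 \supseteq \cdots \supseteq \Li_s$, starting from $\Li_0 = \Li(Y_i,Z_j)$. Let $W_m$ be the set of coordinates that belong to at least $|\Li_m|/L$ members of $\Li_m$. Then $|W_m| \le Lw$. If $v_m \in b \setminus W_{m-1}$, we {\it update} the list by setting $\Li_m = \{x \in \Li_{m-1} : v_m \in x\}$. Otherwise we set $\Li_m = \Li_{m-1}$.

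All the lists contain $X$, and they are determined by $\pi_{\Pa}$, $Y_i$, $Z_j$ and the sample. An update shrinks the list by a factor of more than $L$. Hence there are at most $B/\log L$ updates.

Call the process {\it successful} if $|b \setminus W_m| \le \frac{w}{2k}$ for some $m < s$. The coordinate $v_m$ is independent of $b$ and $W_{m-1}$. So whenever $|b \setminus W_{m-1}| > \frac{w}{2k}$, step $m$ is an update with conditional probability at least $\frac{w}{2kn}$. Let $q$ be the probability that the process is not successful. The expected number of updates is at least $q \cdot \frac{sw}{2kn} = \frac{q\tau}{4k}$, and therefore
\[
q ~\le~ \frac{4kB}{\tau \log L} ~\le~ \frac{4k}{\theta \log L} ~=~ \theta .
\]

If the process is successful, then $|X \setminus W_m| \le w/k$ for some $m$. There are at most $1 + B/\log L \le 2B$ distinct sets $W_m$. By sparsity, this leaves at most $2KB$ candidates for $X$. If the process is not successful, there are at most $2^B$ candidates. Spending one bit to distinguish the two cases, we get
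\[
H(X \mid \pi_{\Pa}, Y_i, Z_j) ~\le~ 1 + \log(2KB) + \theta B ~\le~ \Delta . \qedhere
\]
\end{proof}

\subsection{The pieces are nearly independent}

\noi For $l \in J$ define the nonnegative quantities
\[
r_l = I(\pi_{A_l}; \pi_{U_l}), \qquad y_l = I(\pi; Y_l \mid \pi_{A_l}), \qquad z_l = I(\pi; Z_l \mid \pi_{U_l}).
\]

\begin{lemma}
\label{lem:slack}
For all distinct $i,j \in J$,
\[
4 \log \Gamma + \sum_{l \in \{i,j\}} (r_l + y_l + z_l) + I(Y_i;Z_j \mid \pi) + I(Y_j;Z_i \mid \pi) ~\le~ 16 \Delta .
\]
\end{lemma}

\begin{proof}
By the chain rule and (\ref{cheap}),
\begin{align*}
H(X \mid Y_l) &~\le~ H(\pi_{A_l} \mid Y_l) + H(\pi \mid \pi_{A_l}, Y_l) + H(X \mid \pi, Y_l) \\
&~\le~ \Delta + H(\pi \mid \pi_{A_l}) - y_l + H(X \mid \pi, Y_l).
\end{align*}
In the same way,
\begin{align*}
H(X \mid Z_l) &~\le~ \Delta + H(\pi \mid \pi_{U_l}) - z_l + H(X \mid \pi, Z_l), \\
H(X) &~\ge~ H(\pi) + H(X \mid \pi) - \Delta .
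\end{align*}
The string $\pi$ carries the same information as the pair $(\pi_{A_l},\pi_{U_l})$. Hence $H(\pi \mid \pi_{A_l}) + H(\pi \mid \pi_{U_l}) - H(\pi) = -r_l$. Substituting in (\ref{excess}) gives
\begin{equation}
\label{one-cut}
2 \log \Gamma + r_l + y_l + z_l ~\le~ 5\Delta + H(X \mid \pi,Y_l) + H(X \mid \pi,Z_l) - H(X \mid \pi).
\end{equation}

Next we pair $Y_i$ with $Z_j$. Apply (\ref{ent2}) conditionally on $\pi$. Lemma~\ref{lem:sample} gives $H(X \mid \pi,Y_i,Z_j) \le \Delta$. By (\ref{ent1}), (\ref{copies}) and (\ref{cheap}), we have $I(Y_i;Z_j \mid X,\pi) \le 2\Delta$. So
\begin{equation}
\label{two-cuts}
H(X \mid \pi,Y_i) + H(X \mid \pi,Z_j) - H(X \mid \pi) ~\le~ 3\Delta - I(Y_i;Z_j \mid \pi).
\end{equation}
Add (\ref{one-cut}) for $l=i$ and for $l=j$, and then use (\ref{two-cuts}) for the pairs $(i,j)$ and $(j,i)$.
\end{proof}

Since $\Gamma \ge 1$, every term on the left hand side in Lemma~\ref{lem:slack} is nonnegative. Since $|J| \ge 2$, the lemma gives $r_l \le 16\Delta$ for every $l \in J$.

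We now show that the part of $X$ missed by both $Y_i$ and $Z_j$ has little entropy on the sample.

\begin{lemma}
\label{lem:class}
Let $i,j \in J$ be distinct, and let $p \in U_i \cap A_j$. Then $H(\pi_p) \le 21 M \Delta$.
\end{lemma}

\begin{proof}
We write
\[
H(\pi_p) ~=~ I(\pi_p;\pi_{-p}) + I(\pi_p; Y_i,Z_j \mid \pi_{-p}) + H(\pi_p \mid \pi_{-p},Y_i,Z_j)
\]
and bound the three summands in turn.

For a set $\Pa$ of patterns let $\phi(\Pa) = I(\pi_{\Pa};\pi_{\Pa^c}) = H(\pi_{\Pa}) + H(\pi_{\Pa^c}) - H(\pi)$. This function is nonnegative and submodular, so $\phi(\Pa \cap \Pa') \le \phi(\Pa) + \phi(\Pa')$. The set $\{p\}$ is an intersection, over $l \in J$, of sets each of which is $A_l$ or $U_l$. Also $\phi(A_l) = \phi(U_l) = r_l$. So the first summand is at most $\sum_{l \in J} r_l \le 16M\Delta$.

For the second summand, the chain rule gives
\begin{align*}
I(\pi_p; Y_i,Z_j \mid \pi_{-p}) &~\le~ I(\pi_p;Y_i \mid \pi_{-p}) + I(\pi_p, Y_i; Z_j \mid \pi_{-p}) \\
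&~=~ I(\pi_p;Y_i \mid \pi_{-p}) + I(\pi_p;Z_j \mid \pi_{-p}) + I(Y_i;Z_j \mid \pi).
\end{align*}
Since $p \notin A_i$, the string $\pi_{A_i}$ is a function of $\pi_{-p}$, and so $I(\pi_p;Y_i \mid \pi_{-p}) \le y_i$. Since $p \notin U_j$, we similarly have $I(\pi_p;Z_j \mid \pi_{-p}) \le z_j$. By Lemma~\ref{lem:slack}, the second summand is at most $16\Delta$.

Finally, $p_i = 0$ and $p_j = 1$, so $p$ is not constant. By Lemma~\ref{lem:sample} and (\ref{cheap}), the third summand is at most $H(X \mid \pi_{-p},Y_i,Z_j) + H(\pi \mid X) \le 2\Delta$.

The total is at most $(16M+18)\Delta$, which is at most $21M\Delta$ because $M \ge 4$.
\end{proof}

\subsection{Completing the proof}

\noi Let $i = i_0$ and $j = j_0$. Every pattern belongs to $A_i$, to $U_j$, or to $U_i \cap A_j$. The last set has at most $2^{M-2}$ elements. By Lemma~\ref{lem:sample}, (\ref{cheap}) and Lemma~\ref{lem:class},
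\begin{align*}
H(X \mid Y_i,Z_j) &~\le~ H(X \mid \pi,Y_i,Z_j) + H(\pi_{A_i} \mid Y_i) + H(\pi_{U_j} \mid Z_j) + \sum_{p \in U_i \cap A_j} H(\pi_p) \\
&~\le~ 3\Delta + 21 M 2^{M-2} \Delta ~\le~ 6M2^M \Delta .
\end{align*}
Comparing this with (\ref{lower}) gives $B \le 14 M 2^M \Delta$. By the choice of $\theta$, the term $M\theta B$ in $\Delta$ contributes exactly $B/2$ to the right hand side. Hence
\[
B ~\le~ 28 M 2^M \big(2M + 1 + \log K + \log B\big).
\]
Since $K \ge 2$, this implies $B = O_k(\log K)$, and hence $\Delta = O_k(\log K)$. By Lemma~\ref{lem:slack}, $\log \Gamma \le 4\Delta = O_k(\log K)$. \qed

\section{Proofs of Theorem~\ref{thm:linear}, Proposition~\ref{pro:random} and Theorem~\ref{thm:sse}}
\label{sec:codes}

\subsection{Proof of Theorem~\ref{thm:linear}}

\noi Let $L = L(2k)$ be the constant of Theorem~\ref{thm:main}, and let $t_0(k) = \lceil 2kL \rceil + 1$. Let $\A$ be the set of codewords of weight at most $w$, and let $|W| \le Lw$. Any $t$ codewords with $|x \setminus W| \le \frac{w}{2k}$ together cover at most
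\[
Lw + \frac{tw}{2k} ~<~ \frac{tw}{k} ~\le~ d_t(C)
\]
coordinates, so they are linearly dependent. Hence there are fewer than $2^t$ such codewords. This means that $\A$ is $(w,2k,L,2^t)$-sparse, and the first claim follows from Theorem~\ref{thm:main} with $c(k) = c_0(2k)$. For the second claim take $g = f$. \qed

\subsection{Proof of Proposition~\ref{pro:random}}

\noi Let $t \ge \max\{6,t_0(2k)\}$ be the smallest even integer of this size, and let $\delta_0 = 2^{-2t}$.

The code has at most $2^r \le 2(n/d)^d$ cosets, and there are at least $(n/2d)^{2d}$ vectors of weight $2d$. So some coset contains at least $\frac12 (n/4d)^d \ge 2^d$ of these vectors. Adding one of them to each of them gives at least $2^d$ codewords of weight at most $4d$. This proves the first claim, for every code of dimension at least $n-r$.

Let $u = td/2$. Call a $t$-dimensional subspace of $\cube$ {\it bad} if its support has size at most $u$. Since $u \ge 3d$, the number of bad subspaces is at most
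\[
\binom nu 2^{ut} ~\le~ \left(\frac{en}{u}\right)^u 2^{ut} ~\le~ \left(\frac{2^t n}{d}\right)^{td/2}.
\]
Each of them is contained in $C$ with probability $2^{-rt} \le (d/n)^{td}$. Hence the expected number of bad subspaces in $C$ is at most
\[
\left(\frac{2^t d}{n}\right)^{td/2} ~\le~ \left(\frac dn\right)^{td/4} ~\le~ \left(\frac dn\right)^{d} ~\le~ \frac1n .
\]
If $C$ contains no bad subspace, then $d_t(C) > td/2 = t \cdot kd/(2k)$. Theorem~\ref{thm:linear}, with $w = kd$ and with $2k$ in place of $k$, now gives the second claim.

For the deterministic construction, list the bad subspaces and choose the rows of the matrix one at a time. A uniformly random row is orthogonal to a given $t$-dimensional subspace with probability $2^{-t}$. So exhaustive search finds a row that multiplies the number of surviving bad subspaces by at most $2^{-t}$. After $r$ steps none survives. The running time is $2^{O(tn)}$. \qed

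\subsection{Proof of Theorem~\ref{thm:sse}}

\noi Let $k = \lceil \frac{8}{\e} \ln \frac{2}{\e} \rceil$, and let $\delta_0$ and $K$ be given by Proposition~\ref{pro:random}. Put $\delta = \min\{\delta_0, \e/4\}$. For large $n$, let $d = \lfloor \delta n \rfloor \ge \delta n/2$, and let $C$ be the code constructed in that proposition. The vertex set of the graph is the group $\cube/C^{\perp}$. Its size $N = |C|$ satisfies $2^{n/2} \le N \le 2^n$, since $r \le n/2$.

Consider the walk that stays in place with probability $\frac12$, and otherwise adds a uniformly random standard basis vector. Let $T$ be the transition operator of $m$ steps of this walk, where
\[
m = \left\lfloor \frac{\e n}{4d} \right\rfloor, \qquad \text{so that} \qquad \frac{\e n}{8d} \le m \le \frac{\e}{2\delta}.
\]
Then $T$ is the normalized adjacency matrix of a Cayley multigraph of degree $(2n)^m = (\log N)^{O_{\e}(1)}$. This graph can be constructed in time $2^{O_{\e}(n)} = N^{O_{\e}(1)}$. The eigenfunctions of $T$ are the characters $\chi_x$ with $x \in C$, and the eigenvalue of $\chi_x$ is $(1-|x|/n)^m$.

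If $|x| \le 4d$, this eigenvalue is at least $1 - 4dm/n \ge 1-\e$. There are at least $2^d \ge N^{\delta/2}$ such codewords. This proves the second claim, with $\rho = \delta/2$.

If $|x| > kd$, the eigenvalue is at most $e^{-kdm/n} \le e^{-k\e/8} \le \e/2$. Let $S$ be a set of $\sigma N$ vertices, where $\sigma>0$. Let $f$ be the projection of $1_S$ on the span of the characters $\chi_x$ with $x \in C$ and $|x| \le kd$. By H\"older's inequality and Proposition~\ref{pro:random},
\[
\|f\|_2^2 ~=~ \langle 1_S, f \rangle ~\le~ \sigma^{3/4} \|f\|_4 ~\le~ K \sigma^{3/4} \|f\|_2 .
\]
So $\|f\|_2^2 \le K^2 \sigma^{3/2}$, and
\[
\frac{\langle 1_S, T 1_S \rangle}{\sigma} ~\le~ \frac{\|f\|_2^2}{\sigma} + \frac{\e}{2} ~\le~ K^2 \sqrt{\sigma} + \frac{\e}{2}.
\]
The left hand side is one minus the expansion of $S$. The first claim follows, with $\mu = \e^2/(4K^4)$. \qed

\section{Proof of Proposition~\ref{pro:stars}}
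\label{sec:stars}

\noi Let $q$ be the probability that two independent uniformly random vectors of weight $d$ are at distance at most $d$. This is the probability that their supports have at least $d/2$ common elements. The expected number of common elements is at most $\delta d$. So Hoeffding's inequality for sampling without replacement \cite{hoeffding} gives $q \le e^{-2(1/2-\delta)^2 d}$. Let $m = \lfloor \frac{1}{2q} \rfloor = 2^{\Omega_{\delta}(n)}$.

We build $C$ in stages. Call a point {\it free} if its distance from every point chosen so far is larger than $d$. Suppose that at least $\frac34$ of the points are free. A uniformly random pair of points at distance $d$ then consists of two free points with probability at least $\frac12$. Hence there is a free point $z$ such that at least half of the sphere of radius $d$ around $z$ is free.

A ball of radius $d$ centered on this sphere covers a $q$-fraction of the sphere. So we can greedily choose $m$ free points on the sphere with pairwise distances larger than $d$. Add these points and $z$ to $C$, and repeat.

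When the process stops, the balls of radius $d$ around the points of $C$ cover more than a quarter of the cube. This gives the bound on $|C|$. The minimal distance of $C$ is $d$, and $G(C,d)$ is a disjoint union of stars with $m$ leaves each. The ratio of edges to vertices is $\frac{m}{m+1}$ in the whole graph, and is at most $\frac{m}{m+1}$ in every induced subgraph. So the graph is $1$-balanced.

Each star has the eigenvalues $\pm\sqrt m$, and all its other eigenvalues are zero. Therefore $\|\lambda\|_2^2 = \frac{2m}{m+1}$ and $\|\lambda\|_4^4 = \frac{2m^2}{m+1}$, so that
\[
\left(\frac{\|\lambda\|_4}{\|\lambda\|_2}\right)^4 ~=~ \frac{m+1}{2} ~=~ 2^{\Omega_{\delta}(n)}. \qquad \qed
\]

\end{document}
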